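\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{gue}{The GUE hypothesis}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\G}{\mathcal{G}}

\begin{document}

\title[Selberg's conjecture on $a$-points]{Selberg's conjecture on the
$a$-points of $\zeta(s)$ under the GUE hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent
This paper concerns the solutions of $\zeta(s)=a$, where $a$ is a fixed
non-zero complex number. Selberg \cite{Selberg2} conjectured that three
quarters of these $a$-points lie to the left of the critical line, and one
quarter to the right. We deduce this conjecture from the GUE hypothesis, and we
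prove it unconditionally on average over the argument of $a$. For an individual
$a$ our result is conditional, and we do not know how to remove the hypothesis.
The Riemann hypothesis is not assumed anywhere.

Throughout, $T$ is large, $\delta=2\pi/\log T$, and $\Pp_T$ and $\E_T$ refer to
a point $t$ chosen uniformly from $[T,2T]$. Let $\omega_t$ be the multiset of
numbers $(\gamma-t)/\delta$, where $\rho=\beta+i\gamma$ runs over the
non-trivial zeros of $\zeta(s)$ with multiplicity. Let $\omega$ be the sine
process, that is, the determinantal point process on $\R$ with kernel
$$
K(x,y)=\frac{\sin \pi(x-y)}{\pi(x-y)}.
$$
We write $\omega(I)$ for the number of points of $\omega$ in a set $I$, and
$\omega(f)$ for the sum of a function $f$ over these points.

\begin{gue}
As $T\to\infty$, the point process $\omega_t$ converges in distribution to
$\omega$ in the vague topology.
\end{gue}

This follows from the customary form of the hypothesis, in which each $n$-level
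correlation of the ordinates converges to that of $\omega$; see \cite{AR}. Let
$N_a^-$, $N_a^0$ and $N_a^+$ count, with multiplicity, the $a$-points with
$T<\operatorname{Im} s\le 2T$ that lie respectively to the left of, on, and to
the right of the critical line. Their sum is asymptotic to
$\frac{T}{2\pi}\log T$.

\begin{theorem}\label{thm1}
Assume the GUE hypothesis, and let $a\neq 0$ be fixed. Then
$$
N_a^-\sim \frac34\cdot\frac{T}{2\pi}\log T,\qquad
N_a^+\sim \frac14\cdot\frac{T}{2\pi}\log T,\qquad
N_a^0=o(T\log T).
$$
\end{theorem}

\begin{theorem}\label{thm2}
Let $r\ne 1$ be a fixed positive number. Unconditionally,
$$
\frac1{2\pi}\int_0^{2\pi}N^-_{re^{i\phi}}\,d\phi\sim
\frac34\cdot\frac{T}{2\pi}\log T,\qquad
\frac1{2\pi}\int_0^{2\pi}N^+_{re^{i\phi}}\,d\phi\sim
\frac14\cdot\frac{T}{2\pi}\log T.
$$
\end{theorem}

The GUE hypothesis describes the positions of the zeros relative to one another,
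whereas Selberg's conjecture depends on the actual phase of
$\zeta(\frac12+it)$. Several other conjectures present the same difficulty, and
our method applies to them too. Let $\theta(t)$ be the Riemann--Siegel function,
and let $Z(t)=e^{i\theta(t)}\zeta(\frac12+it)$ be Hardy's function. The Gram
points are the large solutions of $\theta(t)\in\pi\Z$, and a Gram interval is
the interval between two consecutive Gram points.

\begin{theorem}\label{thm3}
Assume the GUE hypothesis. Then as $T\to\infty$:
\begin{enumerate}
\item[(i)] $\Pp_T(Z(t)>0)\to\frac12$;
\item[(ii)] $\arg\zeta(\frac12+it)$ becomes uniformly distributed modulo
$2\pi$, so that $\operatorname{Re}\zeta(\frac12+it)$ is negative half of the
time;
\item[(iii)] $|\zeta(\frac12+it)|$ obeys Benford's law, meaning that
$\log_b|\zeta(\frac12+it)|$ becomes uniformly distributed modulo $1$ for each
$b>1$;
\item[(iv)] for each $k\ge0$, the proportion of Gram intervals in $[T,2T]$ that
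contain exactly $k$ ordinates tends to $\Pp(\omega([0,1])=k)$.
\end{enumerate}
\end{theorem}

Part (i) was conjectured by Gonek and Ivi\'c \cite{GI}, part (iii) by
Kontorovich and Miller \cite{KM}, and part (iv) by Fujii \cite{Fujii}.

Let $N(t)$ be the number of zeros with $0<\gamma\le t$, and put
$S(t)=N(t)-\theta(t)/\pi-1$. If the GUE hypothesis holds with a rate, we also
obtain the asymptotic formula that Selberg \cite{Selberg2} predicted for the
number of sign changes of $S(t)$.

\begin{theorem}\label{thm4}
Suppose there is a constant $c>0$ such that, uniformly for intervals
$I,J\subset[0,(\log T)^c]$, the law of $(\omega_t(I),\omega_t(J))$ is within
$O((\log T)^{-c})$ of the law of $(\omega(I),\omega(J))$ in total variation.
Then the number of sign changes of $S(t)$ in $[T,2T]$ is
$$
\sim \frac{T\log T}{\sqrt{\pi\log\log T}}.
$$
\end{theorem}

Theorems \ref{thm1}--\ref{thm3} come from three propositions. Put
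$$
L(t)=\log|\zeta(\tfrac12+it)|,\qquad V=\sqrt{\tfrac12\log\log T}.
$$
We shall use Selberg's unconditional central limit theorem
\cite{Selberg1,Selberg2}, which states that under $\Pp_T$ each of $L(t)/V$ and
$\pi S(t)/V$ converges in distribution to a standard Gaussian. (For $L(t)$, see
also Radziwi\l\l\ and Soundararajan \cite{RS}.) Since $Z(0)<0$, and zeros off
the critical line come in pairs with equal ordinates, for $t>0$ not an ordinate
we have
\begin{equation}\label{sign}
Z(t)=(-1)^{N(t)+1}e^{L(t)}.
\end{equation}
By Stirling's formula, for $T/2\le t\le 3T$,
\begin{equation}\label{theta}
\delta\,\theta'(t)/\pi=1+O(1/\log T).
\end{equation}

Write $a=re^{i\phi}$, and define the shifted Gram points $g_n$ by
$\theta(g_n)=n\pi-\phi$. Let $\G$ be the set of $n$ with $T<g_n\le 2T$, so that
$|\G|\sim T/\delta$. The numbers
$$
x_n=\zeta(\tfrac12+ig_n)/a=(-1)^nZ(g_n)/r
$$
are real. Our first proposition, which is unconditional, says that they
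determine how the $a$-points are divided by the critical line.

\begin{proposition}\label{prop1}
Up to an error $O(T)$, the quantities $N_a^-$, $N_a^0$ and $N_a^+$ equal the
number of $n\in\G$ with $x_n<1$, with $x_n=1$, and with $x_n>1$ respectively.
For $a\ne1$ the error is $O(\log T)$, uniformly for $a$ in compact subsets of
$\mathbb{C}\setminus\{0,1\}$.
\end{proposition}

The main step is to show that the phases of $\zeta(\frac12+it)$ are
equidistributed, and independent both of its size and of the nearby zeros.

\begin{proposition}\label{prop2}
Assume the GUE hypothesis. Fix $\alpha_1,\alpha_2>0$ and an integer $q\ge1$.
Under $\Pp_T$, the five random variables
$$
\omega_t,\qquad L(t)/V,\qquad L(t)\bmod \alpha_1,\qquad
\theta(t)\bmod\alpha_2,\qquad N(t)\bmod q
$$
converge jointly in distribution to independent limits. The first limit is
$\omega$, the second is a standard Gaussian, and the other three are uniform on
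$\R/\alpha_1\Z$, $\R/\alpha_2\Z$ and $\Z/q\Z$.
\end{proposition}

It then remains to pass from a continuous variable $t$ to the points $g_n$.

\begin{proposition}\label{prop3}
Assume the GUE hypothesis. Fix $\phi$, and choose $n$ uniformly from $\G$. Then
$g_n$ is an ordinate with probability $o(1)$, and
$$
\omega_{g_n},\qquad L(g_n)/V,\qquad n+N(g_n)\bmod 2
$$
converge jointly in distribution to independent limits, which are $\omega$, a
standard Gaussian, and a uniform element of $\Z/2\Z$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that $g_n$ is not an ordinate. By \eqref{sign}, we have $x_n>1$
precisely when $n+N(g_n)$ is odd and $L(g_n)>\log r$, while $x_n=1$ forces
$L(g_n)=\log r$. Since $(\log r)/V\to0$, Proposition \ref{prop3} shows that the
first event has probability $\frac14+o(1)$, and the second has probability
$o(1)$. Now apply Proposition \ref{prop1}.
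\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Each $t\in(T,2T]$ with $|\zeta(\frac12+it)|>r$ is a point $g_n$ with $x_n>1$ for
exactly one $\phi\in[0,2\pi)$, and locally this $\phi$ equals $-\theta(t)$ plus
a constant. Changing variables and using the central limit theorem,
$$
\int_0^{2\pi}\#\{n\in\G:\ x_n>1\}\,d\phi
=\int_T^{2T}\one_{L(t)>\log r}\,\theta'(t)\,dt\sim\frac{T}{4}\log T.
$$
For given $T$, the equation $x_n=1$ has a solution with $n\in\G$ for only
finitely many $\phi$. The theorem follows from Proposition \ref{prop1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By \eqref{sign}, $Z(t)$ is positive when $N(t)$ is odd, and
$\arg\zeta(\frac12+it)\equiv\pi N(t)+\pi-\theta(t)$ modulo $2\pi$. Thus
(i)--(iii) follow from Proposition \ref{prop2} with $\alpha_1=\log b$,
$\alpha_2=2\pi$ and $q=2$. Since $g_{n+1}-g_n\sim\delta$ by \eqref{theta}, part
(iv) follows from Proposition \ref{prop3} with $\phi=0$.
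\end{proof}

The propositions are proved in Sections 2--4, and Theorem \ref{thm4} in
Section 5. In Section 6 we describe earlier work and the limits of the method.

\section{Proof of Proposition \ref{prop1}}

\noindent
Put $\mathcal E=\log T$ if $a\ne1$, and $\mathcal E=T$ if $a=1$. Raising the
heights $T$ and $2T$ by a sufficiently small amount changes none of the counts,
so we may suppose that there is no $a$-point and no $g_n$ at either height.

Choose $B\ge2$ so that for $\operatorname{Re}s\ge B$ we have
$|\zeta(s)-1|\le\frac12|a-1|$ if $a\neq1$, and
$|2^s(\zeta(s)-1)-1|\le\frac12$ if $a=1$. There are no $a$-points in this
half-plane, and $\arg(\zeta(s)-a)$ changes by $O(\mathcal E)$ between $B+iT$ and
$B+2iT$. At the heights $T$ and $2T$, it changes by $O(\log T)$ along any
horizontal segment in $-1\le\operatorname{Re}s\le B$, by the usual application
of Jensen's formula \cite[\S9.4]{Titchmarsh}. The functional equation and
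Stirling's formula show that $|\zeta(s)|\gg T^{3/2}$ when
$\operatorname{Re}s\le-1$ and $\operatorname{Im}s\ge T$, and that
$\arg(\zeta(-1+it)-a)=-2\theta(t)+O(1)$ for a suitable continuous branch. The
argument principle now gives Landau's formula
\begin{equation}\label{total}
N_a^-+N_a^0+N_a^+=\frac{\theta(2T)-\theta(T)}{\pi}+O(\mathcal E)
=|\G|+O(\mathcal E).
\end{equation}
These estimates have the uniformity claimed in the proposition.

Next consider the curve
$$
w(t)=\zeta(\tfrac12+it)/a=e^{-i(\theta(t)+\phi)}Z(t)/r .
$$
It can be real and non-zero only at the points $g_n$, where
\begin{equation}\label{cross}
w(g_n)=x_n,\qquad \operatorname{Im}w'(g_n)=-\theta'(g_n)\,x_n.
\end{equation}
The $a$-points on the critical line are therefore the points
$s=\frac12+ig_n$ with $x_n=1$. At such a point
$\operatorname{Re}(\zeta'(s)/a)=\operatorname{Im}w'(g_n)<0$. Hence these
$a$-points are simple, which gives the formula for $N_a^0$. Moreover, each of
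them moves to the left when $a$ is replaced by $(1+\epsilon)a$ with $\epsilon>0$
small.

Keeping $T$ fixed, take $\epsilon$ sufficiently small. Then
$\zeta(s)-(1+\epsilon)a$ has exactly $N_a^+$ zeros inside the rectangle
$[\frac12,B]\times[T,2T]$, and none on its boundary. Its argument changes by
$O(\mathcal E)$ along the right, top and bottom sides. On the left side, $w(t)$
meets the ray $(1+\epsilon,\infty)$ exactly at the points $g_n$ with $x_n>1$. By
\eqref{cross}, as $t$ increases every such crossing is from the upper half-plane
to the lower. So, as $t$ decreases from $2T$ to $T$, the argument of
$w(t)-1-\epsilon$ increases by $2\pi\#\{n\in\G:\ x_n>1\}+O(1)$. This proves the
formula for $N_a^+$, and the formula for $N_a^-$ follows from \eqref{total}.

\section{Proof of Proposition \ref{prop2}}

\noindent
The quantities $L(t)$ and $N(t)$ are not determined by the zeros near $t$, but
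their second differences nearly are. Weyl differencing will therefore turn the
averages we need into multiplicative statistics of the sine process. We first
bound such statistics.

\begin{lemma}\label{lem1}
Let $U$ be a measurable function on $\R$ with $|U|=1$, equal to $1$ outside a
bounded set. Then
$$
\Big|\E\prod_{y\in\omega}U(y)\Big|\le
\exp\Big(-\frac14\iint|U(x)-U(y)|^2K(x,y)^2\,dx\,dy\Big).
$$
\end{lemma}

\begin{proof}
Put $g=U-1$, and regard $K$ as an orthogonal projection on $L^2(\R)$. The
operator $KgK$ is of trace class, and expanding the product in terms of the
correlation functions shows that the expectation is the Fredholm determinant
$\det(1+KgK)$. The operator $1+KgK$ acts as $KUK$ on the range of $K$, and as
the identity on the orthogonal complement. Put $C=(1-K)UK=(1-K)gK$, so that
$\|C\|\le1$. Since $|U|=1$, we have $(KUK)^*(KUK)=K-C^*C$, and hence
$$
|\det(1+KgK)|^2=\det(1-C^*C)\le\exp(-\|C\|_{HS}^2).
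$$
Finally, using $\int K(x,y)^2dy=1$,
\begin{align*}
\|C\|^2_{HS}=\|gK\|_{HS}^2-\|KgK\|_{HS}^2
&=\int|g(x)|^2dx-\iint \overline{g(x)}g(y)K(x,y)^2\,dx\,dy\\
&=\frac12\iint|g(x)-g(y)|^2K(x,y)^2\,dx\,dy. \qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem2}
Fix $A\ge1$, and real numbers $\lambda,\mu$ such that $\lambda\ne0$ or
$e^{i\mu}\ne1$. Put $u(y)=|y|^{i\lambda}\exp(i\mu\one_{y\le0})$. There is a
constant $c_1>0$ with the following property for all large $Y$. If $U$ is as in
Lemma \ref{lem1}, and there is a constant $z$ of modulus $1$ such that
$|U(y)-zu(y)|\le c_1$ for $A\le|y|\le Y$, then
$$
\Big|\E\prod_{y\in\omega}U(y)\Big|\le Y^{-c_1}.
$$
\end{lemma}

\begin{proof}
The function $u$ is continuous and non-constant on $\R\setminus\{0\}$. So there
are $c_0>0$ and disjoint compact intervals $I,J\subset\R\setminus\{0\}$ of
positive length with $|u(x)-u(y)|\ge3c_0$ on $I\times J$. As
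$u(by)=b^{i\lambda}u(y)$ for $b>0$, the same inequality holds on $bI\times bJ$.
By the Riemann--Lebesgue lemma, as $b\to\infty$,
$$
\iint_{bI\times bJ}K(x,y)^2\,dx\,dy\to
\frac1{2\pi^2}\iint_{I\times J}\frac{dx\,dy}{(x-y)^2}>0 .
$$
Let $b$ run over the powers of a large constant, so that the rectangles
$bI\times bJ$ are disjoint. For $\gg\log Y$ of these powers, both $bI$ and $bJ$
lie in the range $A\le|y|\le Y$. If $c_1\le c_0$, then $|U(x)-U(y)|\ge c_0$ on
the corresponding rectangles. The integral in Lemma \ref{lem1} is therefore
$\gg\log Y$, and the lemma follows on taking $c_1$ small enough.
\end{proof}

The next lemma is unconditional, and controls the effect of distant zeros. For
$R>0$ put
$$
W_R(t)=\sum_{y\in\omega_t,\ |y|>R}\frac1{y^2}.
$$

\begin{lemma}\label{lem3}
Let $R>0$ be fixed. Then $\E_TW_R(t)\ll1/R+1/T$. For $T\le t\le2T$, the function
$$
x\longmapsto L(t+x\delta)-\sum_{|\gamma-t|\le R\delta}
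\log|\tfrac12+i(t+x\delta)-\rho|
$$
extends smoothly to $|x|\le R/2$, and there its second derivative is
$O(W_R(t)+1/T)$. The implied constants are absolute.
\end{lemma}

\begin{proof}
Each of the $O(T\log T)$ zeros with $|\gamma|\le3T$ contributes at most
$2\delta/(RT)$ to $\E_TW_R(t)$. The other zeros contribute
$\ll\delta^2\sum_{|\gamma|>3T}\gamma^{-2}\ll1/T$. This proves the first claim.
For $s=\frac12+i(t+x\delta)$, Hadamard's product and Stirling's formula give
$$
\Big(\frac{\zeta'}{\zeta}\Big)'(s)=-\sum_\rho\frac1{(s-\rho)^2}
+O\Big(\frac1T\Big).
$$
If $|\gamma-t|>R\delta$ and $|x|\le R/2$, then $|s-\rho|\ge\frac12|\gamma-t|$
whatever the value of $\beta$. The second claim follows.
\end{proof}

We need one more tool, van der Corput's inequality. Let $F$ be bounded and
measurable, and let $1\le H\le\log T$. Replacing $F(t)$ by
$H^{-1}\int_0^HF(t+x\delta)\,dx$ and applying Cauchy--Schwarz, we find that
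\begin{equation}\label{vdc}
|\E_TF(t)|^2\le\int w_H(h)\,\big|\E_TF(t+h\delta)\overline{F(t)}\big|\,dh
+O\Big(\frac{\|F\|_\infty^2}{T}\Big),
\end{equation}
where $w_H(h)=H^{-1}\max(0,1-|h|/H)$ is a probability density.

\begin{proof}[Proof of Proposition \ref{prop2}]
Each of the five variables is tight, so it is enough to identify the limit of
their joint characteristic function. Fix real numbers $\kappa,\lambda,\mu,\nu$
and a real continuous function $f$ supported in $(-A,A)$, where $A\ge 1$. Put
$$
\Phi(t)=\omega_t(f)+\Big(\lambda+\frac{\kappa}{V}\Big)L(t)+\mu N(t)+\nu\theta(t).
$$
We must show that $\E_Te^{i\Phi(t)}$ tends to $e^{-\kappa^2/2}\,\E e^{i\omega(f)}$
when $\lambda=\nu=0$ and $e^{i\mu}=1$, and that it tends to $0$ otherwise.

For fixed real $h$ and $k$, define the second differences
\begin{align*}
D_{h,k}F(t)&=F(t+(h+k)\delta)-F(t+h\delta)-F(t+k\delta)+F(t),\\
\Delta p(y)&=p(y-h-k)-p(y-h)-p(y-k)+p(y).
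\end{align*}
Since $\omega_{t+h\delta}$ is $\omega_t$ translated by $-h$, we have
$$
D_{h,k}\,\omega_t(f)=\omega_t(\Delta f),\qquad
D_{h,k}N(t)=\omega_t(\Delta\one_{y\le0}),
$$
and both $\Delta f$ and $\Delta\one_{y\le 0}$ have compact support. By
\eqref{theta}, $D_{h,k}\theta(t)=o(1)$.

Fix $R>2(|h|+|k|)$. A zero off the critical line gives a multiple point of
$\omega_t$. The configurations with a multiple point in $[-R,R]$ form a closed
set, which has probability zero for the sine process. So by the GUE hypothesis,
with probability $1-o(1)$ all the zeros with $|\gamma-t|\le R\delta$ are on the
critical line. In that event Lemma \ref{lem3} gives
\begin{equation}\label{second}
D_{h,k}L(t)=\sum_{y\in\omega_t,\ |y|\le R}\Delta\log|y|
+O\big(|hk|(W_R(t)+1/T)\big).
\end{equation}
The sum over $y$ converges in distribution, because the summand is continuous
away from finitely many points, and almost surely $\omega$ avoids these. In
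particular, $D_{h,k}L(t)$ is bounded in probability.

\smallskip
\emph{Case 1: $\lambda\ne0$ or $e^{i\mu}\ne1$.} Put
$$
U_R(y)=\exp\big(i\Delta f(y)+i\mu\,\Delta\one_{y\le0}
+i\lambda\one_{|y|\le R}\,\Delta\log|y|\big).
$$
The terms of $D_{h,k}\Phi$ involving $\kappa$ and $\nu$ tend to zero in
probability. Hence \eqref{second}, Lemma \ref{lem3} and the GUE hypothesis give
\begin{equation}\label{transfer}
\limsup_{T\to\infty}\big|\E_Te^{iD_{h,k}\Phi(t)}\big|\le
\Big|\E\prod_{y\in\omega}U_R(y)\Big|+O\Big(\frac{|\lambda hk|}{R}\Big).
\end{equation}
Suppose that $M=\min(|h|,|k|,|h+k|)$ is large, and that $A\le|y|\le\sqrt M$.
Then $\Delta f(y)=0$, the function $\Delta\one_{y\le0}$ differs from
$\one_{y\le0}$ by a constant, and
$$
\Delta\log|y|=\log|y|+\log\frac{|h+k|}{|hk|}+O(M^{-1/2}).
$$
Thus $U_R(y)=zu(y)+O(M^{-1/2})$ in this range, with $u$ as in Lemma \ref{lem2}
and $|z|=1$. By that lemma, the first term on the right of \eqref{transfer} is
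at most $M^{-c_1/2}$, independently of $R$. Letting $R\to\infty$, we see that
the left side of \eqref{transfer} is at most $M^{-c_1/2}$.

Now apply \eqref{vdc} twice, with $H$ fixed and large, to obtain
$$
|\E_Te^{i\Phi(t)}|^4\le\iint w_H(h)w_H(k)\,
\big|\E_Te^{iD_{h,k}\Phi(t)}\big|\,dh\,dk+o(1).
$$
The pairs $(h,k)$ with $M\le\sqrt H$ have weight $O(H^{-1/2})$. By Fatou's
lemma, the limit superior of the left side is therefore
$O(H^{-1/2}+H^{-c_1/4})$. Since $H$ is arbitrary, $\E_Te^{i\Phi(t)}\to0$.

\smallskip
\emph{Case 2: $\lambda=0$ and $e^{i\mu}=1$.} We first show that, for each
fixed $h$,
\begin{equation}\label{slow}
\big(L(t+h\delta)-L(t)\big)/V\to0\quad\text{in probability}.
\end{equation}
For any fixed positive integer $m$ we have the identity
$$
m\big(L(t+h\delta)-L(t)\big)=L(t+mh\delta)-L(t)-\sum_{j=1}^{m-1}D_{h,jh}L(t),
$$
and the last sum is bounded in probability. So if $\epsilon>0$, then
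$$
\Pp_T\big(|L(t+h\delta)-L(t)|>\epsilon V\big)\le
2\,\Pp_T\big(|L(t)|>m\epsilon V/3\big)+o(1).
$$
By the central limit theorem the right side is small when $m$ is large, and
\eqref{slow} follows.

Put $G(t)=\exp(i\kappa L(t)/V+i\nu\theta(t))$. By \eqref{theta} and
\eqref{slow}, $G(t+h\delta)\overline{G(t)}$ tends to $e^{i\pi\nu h}$ in
probability. If $\nu\neq0$, then taking $h=1/\nu$ shows that $\E_TG(t)\to0$. If
$\nu=0$, then $\E_TG(t)\to e^{-\kappa^2/2}$ by the central limit theorem. It
remains to prove that $\E_TG(t)\Psi(\omega_t)\to0$, where
$\Psi(\omega)=e^{i\omega(f)}-\E e^{i\omega(f)}$. By \eqref{vdc} and the GUE
hypothesis,
$$
\limsup_{T\to\infty}|\E_TG(t)\Psi(\omega_t)|^2\le
\int w_H(h)\,\big|\E\,\Psi(\omega-h)\overline{\Psi(\omega)}\big|\,dh .
$$
The sine process is mixing under translations \cite[\S3]{Soshnikov}, so the
expectation in the integrand tends to $0$ as $|h|\to\infty$. Letting
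$H\to\infty$ finishes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop3}}

\noindent
Fix $0<\eta<\frac1{10}$, and let $\mathcal A$ be the event that
$0\le\theta(t)+\phi-n\pi\le\pi\eta$ for some integer $n=n(t)$. By \eqref{theta},
the values of $t$ belonging to a given $n$ form an interval of length
$(1+o(1))\eta\delta$ starting at $g_n$. Thus $\Pp_T(\mathcal A)\to\eta$, and
conditionally on $\mathcal A$ the law of $n$ is within $o(1)$ in total variation
of the uniform law on $\G$.

Both the event $\mathcal A$ and the parity of $n$ are determined by
$\theta(t)\bmod2\pi$. Proposition \ref{prop2} therefore shows that,
conditionally on $\mathcal A$, the triple
\begin{equation}\label{triple}
\big(\omega_t,\ L(t)/V,\ n+N(t)\bmod2\big)
\end{equation}
has the limit described in Proposition \ref{prop3}. We compare it with the
triple at $g_n$.

Let $\mathcal B$ be the event that $\omega_t$ has no point in $[-4\eta,4\eta]$.
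Since $\omega$ has intensity $1$, we have
$\Pp_T(\mathcal B\mid\mathcal A)\ge1-8\eta-o(1)$. On $\mathcal A$ we have
$t-2\eta\delta\le g_n\le t$. So on $\mathcal A\cap\mathcal B$ the point $g_n$ is
not an ordinate, and $N(g_n)=N(t)$. Furthermore, Lemma \ref{lem3} with $R=4\eta$
shows that $x\mapsto L(t+x\delta)$ has second derivative $O(W_{4\eta}(t)+1)$ on
$[-2\eta,0]$. Comparing this function with its linear interpolant, we get
$$
|L(g_n)-L(t)|\le|L(t-2\eta\delta)-L(t)|+O(W_{4\eta}(t)+1).
$$
By \eqref{slow} and Lemma \ref{lem3}, the right side divided by $V$ tends to
zero in probability. This remains true conditionally on $\mathcal A$, because
$\Pp_T(\mathcal A)\to\eta>0$. Lastly, if $f$ is a fixed real Lipschitz function
supported in $[-A,A]$, then on $\mathcal A$
$$
|\omega_{g_n}(f)-\omega_t(f)|\ll\eta\,\omega_t([-A-1,A+1]),
$$
and conditionally on $\mathcal A$ the count on the right converges in
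distribution to a variable of mean $2A+2$.

Consequently, for fixed real $\kappa$ and either choice of sign, the mean over
$n\in\G$ of
$$
(\pm1)^{n+N(g_n)}\exp\big(i\omega_{g_n}(f)+i\kappa L(g_n)/V\big)
$$
differs by $O_f(\eta)+o(1)$ from the corresponding conditional mean for
\eqref{triple}. Here we omit those $g_n$ that are ordinates, whose proportion is
at most $8\eta+o(1)$. Since $\eta$ is arbitrary, the proposition follows.

\section{Proof of Theorem \ref{thm4}}

\noindent
We may suppose that $c\le\frac13$. Take $\phi=0$, so that the $g_n$ are the Gram
points, and put $\ell=\log\log T$ and $\eta=\ell^{-2}$.

For large $t$, the function $S(t)$ decreases strictly between ordinates and
jumps upwards at each ordinate. It therefore passes from positive to negative
values exactly at those zeros of $S$ that are not ordinates, and every zero of
$S$ is a Gram point. Passages in the two directions alternate. So the number of
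sign changes in $[T,2T]$ is $2Q+O(1)$, where $Q$ counts the $n\in\G$ such that
$S(g_n)=0$ and $g_n$ is not an ordinate. We must show that
\begin{equation}\label{goal}
Q\sim\frac T\delta\sqrt{\frac\pi\ell}.
\end{equation}
Call $n\in\G$ \emph{bad} if there is an ordinate within $2\eta\delta$ of $g_n$.

\begin{lemma}\label{lem4}
Under the hypothesis of Theorem \ref{thm4}, there are $O(T/(\delta\ell))$ bad
values of $n$.
\end{lemma}

\begin{proof}
Let $b_n=1$ if $n\in\G$ is bad, and let $b_n=0$ for all other integers $n$. Put
$M=\lfloor\ell^2\rfloor$, and suppose that $b_nb_{n+j}=1$ for some $1\le j\le M$.
By \eqref{theta}, $g_{n+j}-g_n=j\delta+o(\eta\delta)$. Hence, for every $t$ in
$[g_n-5\eta\delta,\,g_n-4\eta\delta]$, the process $\omega_t$ has a point in
$[0,8\eta]$ and another in $[j,j+8\eta]$. The two-point correlation function of
$\omega$ is at most $1$, so by our hypothesis this event has probability at most
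$64\eta^2+O((\log T)^{-c})\ll\eta^2$. The intervals of $t$ belonging to
different $n$ are disjoint, and thus $\sum_nb_nb_{n+j}\ll\eta T/\delta$. By
Cauchy--Schwarz,
$$
\Big(M\sum_nb_n\Big)^2\le(|\G|+M)\sum_m\Big(\sum_{j=1}^Mb_{m+j}\Big)^2
\ll\Big(\frac T\delta\Big)^2(M+M^2\eta),
$$
which proves the lemma.
\end{proof}

\begin{lemma}\label{lem5}
Assume the hypothesis of Theorem \ref{thm4}, and put
$\varphi(\mu)=\E_Te^{i\mu S(t)}$. Suppose that $|\mu|\le\ell^6$, and write
$\mu=2\pi k+\epsilon$ with $k\in\Z$ and $|\epsilon|\le\pi$. Then, for some
constant $c_2>0$,
\begin{equation}\label{cf1}
\varphi(\mu)\ll\exp(-c_2\epsilon^2\ell).
\end{equation}
If $k\neq0$, then also
\begin{equation}\label{cf2}
\varphi(\mu)\ll|\epsilon/k|+1/\log T.
\end{equation}
\end{lemma}

\begin{proof}
Put $H=(\log T)^c$. For $0<h\le H$, \eqref{theta} gives
\begin{equation}\label{incr}
S(t+h\delta)-S(t)=\omega_t((0,h])-h+O(h/\log T).
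\end{equation}
Let $b=|1-e^{i\mu}|^2/(2\pi^2)$, so that $\epsilon^2\ll b\le 2/\pi^2$. For
$h\ge1$ we have
$$
\int_{0}^h\int_{\R\setminus[0,h]}K(x,y)^2\,dy\,dx
=\int_\R K(x,0)^2\min(|x|,h)\,dx=\frac{\log h}{\pi^2}+O(1).
$$
So Lemma \ref{lem1} gives $\E e^{i\mu\omega((0,h])}\ll h^{-b}$, and for $h<1$
this bound is trivial. Now apply \eqref{vdc} to $e^{i\mu S(t)}$, noting that $h$
and $-h$ contribute equally up to $O(1/T)$. Using \eqref{incr} and our
hypothesis, we obtain
$$
|\varphi(\mu)|^2\ll\frac1H\int_0^Hh^{-b}\,dh+(\log T)^{-c}
+\frac{\ell^6H}{\log T}\ll H^{-b}.
$$
This proves \eqref{cf1}.

For \eqref{cf2}, take $h=\pi/|\mu|$ and write $m=\omega_t((0,h])$. By
\eqref{incr},
$$
e^{i\mu(S(t+h\delta)-S(t))}=-e^{i\epsilon m}+O(1/\log T)
=-1+O(|\epsilon|m+1/\log T).
$$
Multiply by $e^{i\mu S(t)}$ and average over $t$. Since $N(3T)\ll T/\delta$, we
have $\E_Tm\ll h\ll1/|k|$, and \eqref{cf2} follows.
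\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Put $\psi(x)=\eta^{-1}\max(0,1-|x|/\eta)$. Then $\psi(S(t))$ vanishes unless
$\theta(t)/\pi$ is within $\eta$ of an integer $n$. If $n$ is not bad, then for
such $t$ we have $S(t)=S(g_n)-(\theta(t)/\pi-n)$, where $S(g_n)$ is an integer.
So by \eqref{theta} the contribution of $n$ to $\int\psi(S(t))\,dt$ is
$(1+o(1))\delta$ if $S(g_n)=0$, and is zero otherwise. A bad $n$ contributes
$O(\delta)$, as do the ends of the range. By Lemma \ref{lem4},
\begin{equation}\label{Q}
Q=(1+o(1))\frac T\delta\,\E_T\psi(S(t))+O\Big(\frac{T}{\delta\ell}\Big).
\end{equation}

Fourier inversion gives
$$
\E_T\psi(S(t))=\frac1{2\pi}\int_\R
\Big(\frac{\sin(\eta\mu/2)}{\eta\mu/2}\Big)^2\varphi(\mu)\,d\mu .
$$
The range $|\mu|>\ell^6$ contributes $O(\ell^{-2})$. In the range
$\pi<|\mu|\le\ell^6$ we use \eqref{cf2} when $|\epsilon|\le\ell^{-1/3}$, and
\eqref{cf1} otherwise. This range contributes
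$$
\ll\sum_{1\le k\le\ell^6}\Big(\frac{\ell^{-2/3}}{k}+\frac1{\log T}
+e^{-c_2\ell^{1/3}}\Big)\ll\ell^{-2/3}\log\ell=o(\ell^{-1/2}).
$$
In the remaining range $|\mu|\le\pi$, substitute $\mu=\pi v/V$. The central
limit theorem for $S(t)$ gives $\varphi(\pi v/V)\to e^{-v^2/2}$ for each $v$,
and \eqref{cf1} justifies dominated convergence. This range therefore
contributes
$$
\sim\frac1{2V}\int_\R e^{-v^2/2}\,dv=\sqrt{\frac\pi\ell}.
$$
Together with \eqref{Q}, this proves \eqref{goal}, and hence the theorem.
\end{proof}

\section{Discussion}

\noindent
Levinson \cite{Levinson} showed that almost all $a$-points lie arbitrarily close
to the critical line. Assuming the Riemann hypothesis, Selberg found that half
of them lie to its left, at distances of order $\sqrt{\log\log T}/\log T$ (see
\cite{Selberg2,Tsang}). His conjecture predicts that the other half divide
evenly between the two sides. The closest earlier work is that of Lester
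\cite{Lester}, who proved that at most half of the $a$-points are on the line.
Under a spacing condition implied by the pair correlation conjecture, he also
proved the central limit theorem for $L(g_n)$, and deduced that
$N_a^0=o(T\log T)$. Those two parts of Proposition \ref{prop3} and Theorem
\ref{thm1} are thus due to him. What is needed beyond them is the formula for
$N_a^+$ in Proposition \ref{prop1}, and the joint distribution of the size and
the \emph{sign} of $x_n$. Our Lemma \ref{lem4} is a quantitative form of
Lester's argument that few Gram points are very close to ordinates. The values
of $\zeta(s)$ at shifted Gram points were studied by Kalpokas and Steuding
\cite{KS}, and Goulden \cite{Goulden} has recently connected these points with
the solutions of $\zeta(s)=f(s)$.

As for Theorem \ref{thm3}, Gonek and Ivi\'c \cite{GI} proved that $Z(t)$ takes
each sign a positive proportion of the time. Assuming the Riemann hypothesis and
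the pair correlation conjecture, they obtained the proportion $0.32909$. The
density with which $\operatorname{Re}\zeta(\sigma+it)$ is negative was studied
for fixed $\sigma>\frac12$ by Arias de Reyna, Brent and van de Lune \cite{ABL}.
Kontorovich and Miller \cite{KM} established Benford's law on lines that
approach the critical line slowly. Random matrix models for Fujii's conjecture
are examined by Hanga and Hughes \cite{HH}. Concerning Theorem \ref{thm4}, Ghosh
\cite{Ghosh} proved unconditionally that $S(t)$ has at least
$T(\log T)^{1-o(1)}$ sign changes; see also \cite{Tsang,Selberg2}.

The principle that ratios of nearby values of $\zeta(s)$ are governed by the
local process of zeros is developed in \cite{CNN,Sodin,NN}. Such ratios
determine $\zeta(s)$ near $\frac12+it$ only up to a constant factor, and
Proposition \ref{prop2} is a statement about that factor. Lemma \ref{lem3}
compares nearby values of $\log|\zeta|$ one zero at a time through Hadamard's
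product, a device also used in \cite[Proposition 1]{RS}. Taking second
differences makes the sum over zeros converge absolutely, which is why we need
no information about distant zeros beyond their density. Lemma \ref{lem1} is an
estimate of a familiar kind. When $U=e^{i\mu}$ on an interval and $U=1$
elsewhere, it follows from the fact that the number of points in the interval is
a sum of independent Bernoulli variables.

The GUE hypothesis enters Theorem \ref{thm1} through correlations of all orders,
and we do not know whether the pair correlation conjecture would be enough. The
correlations that have been proved so far seem insufficient. Lagarias and
Rodgers \cite{LR} showed that they are compatible with a point process supported
on a translate of $\frac12\Z$, and they do not appear to prevent such a lattice
from being aligned with the Gram points. Finally, Theorem \ref{thm4} concerns an
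event whose probability tends to zero, and a limit theorem without a rate gives
us no control on such an event. This is the reason for the stronger hypothesis
there.

\end{document}
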